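\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\operatorname{OPT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\DP}{\operatorname{DP}}

\begin{document}

\title{Polynomial-time approximation schemes for branched transport and concave-cost networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given sources and sinks in Euclidean space and a concave function $f$, we want the cheapest network that carries the supply to the sinks, where a segment with flow $x$ costs $f(x)$ per unit length and junctions may be placed anywhere. This is Gilbert's 1967 generalization of the Steiner tree problem, also studied as branched transport and as geometric buy-at-bulk design. It is NP-hard. The strongest earlier guarantee we know of is a quasi-polynomial-time approximation scheme for planar instances with polynomial total supply \cite{czumaj}.

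We give polynomial-time approximation schemes (PTASs). In the plane, for every concave $f$, we find a $(1+\eps)$-approximate network in time $(M/\eps)^{O(1/\eps)}$, where $M$ is the total integer supply and demand. For the branched transport cost $f(x)=x^\alpha$, we allow $n$ arbitrary rational supplies in any fixed dimension $d$, and take time $n^{O(1/\eps^d)}$. Our approach adapts the sliding window of magnitudes that Compton \cite{compton} used for minimum-entropy couplings.
\end{abstract}

\section{Introduction}

An instance of the concave-cost network problem consists of terminals $z_1,\dots,z_n\in\mathbb{Q}^d$, integer supplies $b_1,\dots,b_n$ that sum to zero, and a nondecreasing concave function $f:[0,\infty)\to[0,\infty)$ with $f(0)=0<f(1)$. A negative supply is a demand, and $f$ may jump at $0$. We must choose finitely many directed segments, with a flow on each, so that the net outflow is $b_i$ at $z_i$ and zero everywhere else. A segment of length $\ell$ with flow $x$ costs $\ell f(x)$, and we minimize the total cost.

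For linear $f$ this is the transportation problem, which is a linear program. For $f$ constant on $(0,\infty)$ and a single sink it is the Euclidean Steiner tree problem, which is NP-hard \cite{ggj}. Between these two cases, flows make detours in order to share a segment, and the best detour depends on how much flow is involved.

\subsection{Related applications}

Gilbert \cite{gilbert} introduced the problem to plan communication networks, where the cost of a link grows sublinearly with its number of channels. Similar economies of scale arise for pipelines \cite{pipeline}. In combinatorial optimization, the problem appears as \emph{buy-at-bulk} design \cite{salman,aa}. Common costs there are $f(x)=\min_k(a_k+s_kx)$, for a menu of cables with fixed and per-unit prices, and the rent-or-buy cost $f(x)=\min(x,\theta)$.

In analysis, the case $f(x)=x^\alpha$ with $0<\alpha<1$ is called \emph{branched transport} \cite{xia,msm}. It models irrigation systems, river basins and blood vessels, and is the subject of the monograph \cite{bcm}. Numerical methods include phase-field approximations \cite{os} and local search over topologies \cite{lippmann}. These methods do not come with a polynomial-time approximation guarantee.

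\subsection{Prior algorithmic guarantees}

In finite metrics, tree embeddings give a logarithmic ratio for buy-at-bulk design \cite{aa,frt}, and constant ratios are known when there is one sink \cite{gmm,gr}. Salman, Cheriyan, Ravi, and Subramanian \cite{salman} gave an early constant ratio for a single sink in the plane.

For Euclidean Steiner trees, Arora \cite{arora} and Mitchell \cite{mitchell} gave PTASs. Arora's argument merges the places where a network crosses a line, which is useful because merging makes the crossings cheaper. That saving disappears wherever $f$ is close to linear. Linear costs also arise in capacitated clustering. There, Arora, Raghavan, and Rao \cite{arr} gave a quasi-polynomial scheme that slightly violates capacities, and Cohen-Addad \cite{ca} later gave a PTAS in the plane.

The closest work to ours is by Czumaj, Czyzowicz, G\k{a}sieniec, Jansson, Lingas, and Zylinski \cite{czumaj}. They gave quasi-polynomial-time schemes for several planar buy-at-bulk problems with polynomial total demand, including the single-sink problem. Their cables have hard capacities, a model that contains the concave costs and also some costs that are not concave. To our knowledge, it has remained open whether concave costs admit a PTAS, even for $f(x)=\sqrt{x}$ in the plane with unit sources and one sink. We show that they do.

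\subsection{Our results}

Our first theorem allows somewhat more general terminals. Each $z_i$ comes with an integer interval $[b_i^-,b_i^+]$, and the solution chooses an integer supply $b_i$ from it. This covers prescribed supplies, as well as sinks that accept any amount. Let $M=\sum_i\max(|b_i^-|,|b_i^+|)$, and let $\opt$ be the minimum cost. All our algorithms are deterministic, and running times omit factors polynomial in the input length.

\begin{theorem}\label{thm:plane}
Let $d=2$, let $f$ be any nondecreasing concave cost, and let $0<\eps<1$. A feasible network of cost at most $(1+\eps)\opt$ can be found in time $(M/\eps)^{O(1/\eps)}$.
\end{theorem}

This is a PTAS for polynomial total supply, the regime of \cite{czumaj}. For branched transport we need no restriction on the supplies, and the dimension can be any constant.

\begin{theorem}\label{thm:branched}
Fix $d\ge2$ and a rational $0<\alpha<1$, and let $f(x)=x^\alpha$. For arbitrary prescribed rational supplies and $0<\eps<1$, a feasible network of cost at most $(1+\eps)\opt$ can be found in time $n^{O(1/\eps^d)}$.
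\end{theorem}

In the plane, large supplies can be handled for every cost that is not nearly constant over a long range.

\begin{theorem}\label{thm:growth}
Let $d=2$, and suppose that an integer $\kappa\ge1$ satisfies $f(2^\kappa x)\ge2f(x)$ for all $x\ge1$. For prescribed integer supplies written in binary and $0<\eps<1$, a feasible network of cost at most $(1+\eps)\opt$ can be found in time $(n2^\kappa)^{O(1/\eps^2)}$.
\end{theorem}

Section~\ref{sec:algo} describes the algorithm for bounded $M$, and Section~\ref{sec:analysis} bounds its error. Section~\ref{sec:large} treats large supplies, and Section~\ref{sec:discuss} lists what is left open.

\subsection{Preliminaries}

Logarithms are base 2. A \emph{measure} is a finitely supported real function on $\mathbb{R}^d$, its \emph{mass} is the sum of its values, and $\delta_p$ is the unit mass at $p$. A \emph{network} $X$ is a finite list of arcs $e=(p_e,q_e)$ with flows $x_e\ge0$. Its divergence and its cost are
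\[
\partial X=\sum_e x_e(\delta_{p_e}-\delta_{q_e}),\qquad \cost(X)=\sum_e\|p_e-q_e\|_2\,f(x_e).
\]
It is \emph{feasible} if $\partial X=\sum_ib_i\delta_{z_i}$ for an allowed choice of supplies. A negative flow stands for a reversed arc. Concavity and $f(0)=0$ imply that $f$ is subadditive. We assume that $f$ can be evaluated to any relative precision in polynomial time; Appendix~\ref{app:precision} deals with rounding errors. We use the following standard fact.

\begin{claim}\label{claim:forest}
Suppose $\partial X$ is integer-valued and supported on $n$ points. Then $X$ can be converted, with no change in divergence, no increase in cost and no new vertices, into a forest with at most $2n$ arcs. Its flows are integers bounded by the total positive divergence.
\end{claim}
\begin{proof}
Delete loops and arcs with zero flow. If there is a directed cycle, lower its flow until an arc vanishes. If there is any other cycle, push flow around it. The amounts that keep all flows nonnegative form a bounded interval, and the cost is concave in the amount. So one endpoint of the interval is no more expensive, and an arc vanishes there. Repeating this leaves a forest.

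A vertex of divergence zero cannot be a leaf, and if it has degree two we shortcut it. Now at most $n$ vertices have degree below three, so there are at most $2n$ arcs. The flow on an arc is the total divergence on one side of it in its tree.
\end{proof}

Projection onto the convex hull of the terminals lengthens no arc. By Claim~\ref{claim:forest} and compactness, there is therefore an optimal network inside this hull with at most $2n$ arcs and integer flows at most $M$. We merge coincident terminals and discard those with interval $\{0\}$, so $n\le M$.

\section{$(1+\eps)$-approximate network algorithm}\label{sec:algo}

We first explain the approach in the plane.

\textbf{A quasi-polynomial approach.} Following Arora \cite{arora}, cut the plane recursively into squares, and let the network cross the side of a square only at equally spaced portals. There are $h=O(\log (M/\eps))$ levels, and each may add a relative error of $\eps/h$, so a side needs about $h/\eps$ portals. A dynamic program can record the flow through every portal. This gives $M^{O(h/\eps)}$ states. For a PTAS, the flow across a side has to be described with $O(h/\eps)$ bits in total.

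Two simple ways of saving bits come to mind, and each fails for $f(x)=1+x/\theta$. We could merge nearby crossings. But merging two flows much larger than $\theta$ saves only a small fraction of what it costs to move them. We could also round the flows. But then a small correction must be sent along the side, and it pays the fixed charge $1$, possibly at every level.

\textbf{A sliding window of flow sizes.} Compton \cite{compton} met a similar obstacle for minimum-entropy couplings, where logarithmically many magnitudes matter at once. His dynamic program tracks only a narrow window of magnitudes, and reaches the next window by splitting masses in half. A charging argument on a modified optimal solution shows that the splitting costs little.

We apply this idea to the flow that crosses a short piece of a side. If that flow is $V$, we split it into at most $m=O(h)$ \emph{packets} of one size, which is a power of two and at least $V/m$. Everything below the window $[V/m,V]$ is kept as a single exact remainder. As the recursion descends and $V$ shrinks, the window slides down and packets are replaced by their halves. The positions of all the packets together take $O(m)$ bits. The packet size will be chosen so that packets lie in a range where $f$ is roughly linear, while merging remainders always yields a saving that pays for the merge.

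Several other ingredients are borrowed. The shifted dissection, and the idea of paying for a modification with the crossings it removes, are from \cite{arora}. Portal flows were compressed for linear costs in \cite{ca}. Our repacking step resembles the compaction step in mergeable quantile summaries \cite{mergeable}. The new part is the choice of packet size and the charging argument of Section~\ref{sec:charge}, which works for all concave costs at once.

\textbf{The algorithm.} We treat two settings together, both with integer supplies bounded by $M$. In the \emph{planar setting}, $d=2$ and $f$ is arbitrary. In the \emph{power setting}, $d$ is any constant and $f$ is a positive multiple of $x^\alpha$. The accuracy is controlled by a power of two $r\ge2$, which will be $\Theta(1/\eps)$.

\textit{\underline{Preprocessing.}} Call a set of terminals \emph{self-sufficient} if $\sum b_i^-\le0\le\sum b_i^+$ over the set. We assume the set of all terminals is self-sufficient, since otherwise there is no solution. Let $G_\rho$ be the graph that joins terminals at distance at most $\rho$. Let $\Delta$ be the least $\rho\geq 0$ for which every component of $G_\rho$ is self-sufficient. If $\Delta=0$, we output the empty network.

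Otherwise, we call the components of $G_{M^2\Delta}$ \emph{groups}, and solve each group separately. A group has diameter at most $M^3\Delta$. Let $\lambda$ be the largest power of two that is at most $\Delta/(rM^2)$. Move each terminal to the center of its cube in the grid $\lambda\mathbb{Z}^d$. After rescaling and translating, the terminals of a group are centers of unit cubes inside $[0,L]^d$, where $L=O(rM^5)$ is a power of two. Put
\[
h=\log(2L),\qquad U=2M^2,
\]
and let $m$ be the power of two with $h\le m<2h$.

\textit{\underline{Cubes, tiles and portals.}} We try every shift $v\in\{0,\dots,L-1\}^d$. The \emph{root} is the cube $[0,2L]^d-v$. Cutting it repeatedly into $2^d$ equal cubes gives the \emph{level-$j$ cubes}, of side $2^j$, for $j=h,\dots,0$.

An \emph{integer hyperplane} is one on which some coordinate equals a fixed integer. On such a hyperplane, the \emph{level-$j$ tiles} are the cells of the grid $(2^j/r)\mathbb{Z}^{d-1}$, shifted by $-v$ in the remaining coordinates, that lie in the root. We write $|\tau|=2^j/r$ for the side length of a level-$j$ tile $\tau$. Each facet of a level-$j$ cube consists of $r^{d-1}$ level-$j$ tiles. For $j\ge1$, a level-$j$ tile consists of $2^{d-1}$ tiles of level $j-1$, its \emph{children}. The \emph{portals} are the centers of the level-$0$ tiles, and their positions do not depend on $v$.

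\textit{\underline{Summaries.}} In the planar setting a tile is a segment. If it has at most $m$ portals, we \emph{mark} all of them. Otherwise we cut it into $m$ equal parts and mark the first portal of each part.

\begin{definition}
In the planar setting, a \emph{summary} on a tile $\tau$ is a measure of mass at most $U$ that is the sum of:
\begin{itemize}
\item at most $m$ \emph{packets}, each placed on a marked portal of $\tau$, whose common size is a power of two $u\ge1$; and
\item one \emph{remainder}, a nonnegative integer mass placed on any portal of $\tau$.
\end{itemize}
In the power setting, a summary consists of a remainder only.
\end{definition}

\begin{claim}\label{claim:count}
A tile has $(rM)^{O(1)}$ summaries.
\end{claim}
\begin{proof}
The remainder has at most $(U+1)2^{h(d-1)}$ choices, and the packet size has at most $1+\log U$. There are at most $\binom{2m}{m}\le16^h$ ways to place at most $m$ identical packets on at most $m$ portals. Finally, $2^h=O(rM^5)$.
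\end{proof}

Let $S$ be a summary on $\tau$, and let $A$ be a nonnegative measure on the portals of $\tau$ with the same mass. We fix a \emph{transfer network} with divergence $A-S$, and write $T(A,S)$ for its cost. In the planar setting, let $A[t]$ and $S[t]$ be the masses at positions up to $t$ along $\tau$. The transfer network sends flow $A[t]-S[t]$ past position $t$, so
\[
T(A,S)=\int_\tau f\big(|A[t]-S[t]|\big)\,dt.
\]
In the power setting, it has one straight arc from each point in the support of $A$ to the remainder of $S$.

\textit{\underline{Dynamic program: states.}} An \emph{interface} $I$ of a level-$j$ cube $Q$ gives two summaries $S_\tau^+,S_\tau^-$ for each level-$j$ tile $\tau$ on the boundary of $Q$. They describe flow crossing $\tau$ in the positive and in the negative coordinate direction. Let $\chi_\tau$ be $1$ on the upper facets of $Q$ and $-1$ on the lower facets, and put
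\[
\out(Q,I)=\sum_\tau\chi_\tau(S_\tau^+-S_\tau^-).
\]
The invariant is that a finite value $\DP[Q,I]$ is the cost of a network with divergence
\begin{equation}\label{eq:invariant}
\sum_{z_i\in Q}b_i\delta_{z_i}-\out(Q,I)
\end{equation}
for some allowed supplies $b_i$.

\textit{\underline{Dynamic program: base case.}} Let $Q$ be a unit cube, and let $P_Q$ consist of its center and the $2dr^{d-1}$ portals on its boundary. All terminals in $Q$ are at the center, and their total supply must equal the mass of $\out(Q,I)$. If their intervals do not allow this, the value is $\infty$. Otherwise the value is the least cost of a network with vertices in $P_Q$ and divergence \eqref{eq:invariant}. By Claim~\ref{claim:forest}, it suffices to try every spanning tree of $P_Q$. On a tree, the divergence determines the flows.

\textit{\underline{Dynamic program: transitions.}} Let $Q$ have level $j\ge1$, and choose interfaces for its $2^d$ subcubes. For a level-$j$ tile $\tau$ on the boundary of $Q$, let $A_\tau^\pm$ be the sum of the chosen summaries $S_{\tau'}^\pm$ over the children $\tau'$ of $\tau$. The choice is \emph{compatible} with $I$ if neighboring subcubes have the same summaries on their common tiles, and each $A_\tau^\pm$ has the same mass as $S_\tau^\pm$.

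For a compatible choice, take the union of the networks of the subcubes. The terms on common tiles cancel, so the union has divergence $\sum_{z_i\in Q} b_i\delta_{z_i}-\sum_\tau\chi_\tau(A_\tau^+-A_\tau^-)$. Add the transfer network of each pair $(A_\tau^\pm,S_\tau^\pm)$, reversed when $\pm\chi_\tau=-1$. The result has divergence \eqref{eq:invariant}. We keep the cheapest compatible choice, as in Algorithm~\ref{alg:dp}.

\begin{algorithm}[h]
\caption{Dynamic program for one group and one shift}\label{alg:dp}
\begin{algorithmic}[1]
\For{$j=0,\dots,h$, each level-$j$ cube $Q$, and each interface $I$ of $Q$}
\If{$j=0$}
\State $\DP[Q,I]\gets$ the base case value
\Else
\State $\DP[Q,I]\gets\infty$
\For{each choice of interfaces $I_{Q'}$ for the subcubes $Q'$ that is compatible with $I$}
\State $\DP[Q,I]\gets\min\big(\DP[Q,I],\ \sum_{Q'}\DP[Q',I_{Q'}]+\sum_\tau\sum_\pm T(A_\tau^\pm,S_\tau^\pm)\big)$
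\EndFor
\EndIf
\EndFor
\State \Return the value of the root with the all-zero interface
\end{algorithmic}
\end{algorithm}

\textit{\underline{Constructing the network.}} For each group we take the best shift and recover a network from the minimizing choices. By \eqref{eq:invariant}, it is feasible for the moved terminals. We then undo the rescaling and join each terminal to its moved copy by an arc with flow $|b_i|$.

\textit{\underline{Running time.}} There are $(rM)^{O(1)}$ groups, shifts and cubes. An interface, and also a transition, involves $O(r^{d-1})$ summaries. The base case tries $r^{O(r^{d-1})}$ trees. By Claim~\ref{claim:count}, the total time is $(rM)^{O(r^{d-1})}$.

\section{Approximation error analysis}\label{sec:analysis}

We modify an optimal network until the dynamic program can find it. There are three steps.
\begin{enumerate}
\item \emph{Preprocessing.} We separate the groups and move all vertices to cube centers.
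\item \emph{Portals.} We bend the arcs so that they cross integer hyperplanes only at portals.
\item \emph{Summaries.} We choose a summary for every tile and bound the cost of all transfers. This is the main step.
\end{enumerate}

\subsection{Preprocessing}

\begin{lemma}\label{lem:pre}
Each group has a network $X^*$ that is feasible for its moved terminals, has at most $2n$ arcs with integer flows at most $M$, and has all its vertices at centers of unit cubes in $[0,L]^d$. In the original scale, these networks cost at most $(1+2\sqrt d/r)\opt$ in total. The arcs that rejoin the terminals to their moved copies cost at most $(\sqrt d/r)\opt$.
\end{lemma}
\begin{proof}
Take an optimal forest with integer flows. Consider the graph joining terminals at distance strictly less than $\Delta$. It has a component $C$ that is not self-sufficient, so the optimal supplies do not sum to zero on $C$. Hence some tree of the forest joins a terminal in $C$ to a terminal outside $C$, and $\opt\ge\Delta f(1)$. In the other direction, we may route along a spanning tree of each component of $G_\Delta$. This gives $\opt\le n\Delta f(M)\le M^2\Delta f(1)$.

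It follows that every tree of the forest has length at most $M^2\Delta$, so its terminals belong to one group. Project each tree onto the convex hull of its group, and move each vertex to the center of its grid cube. Each of the at most $2n$ arcs grows by at most $\sqrt d\,\lambda$. The added cost is at most
\[
2n\sqrt d\,\lambda f(M)\le2\sqrt d\,M^2\lambda f(1)\le\frac{2\sqrt d}{r}\Delta f(1)\le\frac{2\sqrt d}{r}\opt.
\]
There are at most $n$ rejoining arcs, each of length at most $\sqrt d\,\lambda$ and flow at most $M$, so the same calculation bounds their cost.
\end{proof}

From now on we fix one group and work in the rescaled coordinates.

\subsection{Portals}

\textbf{Modification.} Translate an arc $(p,q)$ of $X^*$ by a generic vector of length at most $1/(2r)$. The translated segment avoids the boundaries of all level-$0$ tiles. It crosses exactly $\|p-q\|_1$ integer hyperplanes, each once and in the interior of a level-$0$ tile. Replace the arc by the path that starts at $p$, visits the portals of these tiles in order, and ends at $q$. Call the resulting network $X^\circ$. Every arc of $X^\circ$ joins two points of $P_Q$ for some unit cube $Q$.

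\textbf{Cost increase.} Each visited portal is within $\sqrt d/r$ of the corresponding point of the original arc. So the arc grows by at most $(2\sqrt d/r)\|p-q\|_1\le(2d/r)\|p-q\|_2$, and
\begin{equation}\label{eq:portal}
\cost(X^\circ)\le(1+2d/r)\cost(X^*).
\end{equation}

For an integer hyperplane $H$, let the measures $\mu_H^+$ and $\mu_H^-$ record the flow that crosses each portal of $H$ in the positive and in the negative direction. Each has mass at most $2nM\le U$. Neither $X^\circ$ nor these measures depend on the shift.

\subsection{Setup for the summaries}

In the planar setting we compare $f$ with a menu of cables whose prices are geometrically separated, as is common in buy-at-bulk design \cite{gmm}. The menu is used only in the analysis.

\begin{claim}\label{claim:cables}
There are finitely many pairs $(a_k,s_k)$ of powers of two with $a_{k+1}\ge2a_k$, $s_{k+1}\le s_k/2$ and $a_k/s_k\ge1$, such that the function
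\[
g(0)=0,\qquad g(x)=\min_k(a_k+s_kx)\quad(x>0)
\]
satisfies $f\le g$ everywhere and $g\le4f$ on $\{1,\dots,M\}$.
\end{claim}
\begin{proof}
For each $y\in\{1,\dots,M\}$, round both entries of $(f(y),f(y)/y)$ up to powers of two, obtaining $(a,s)$. For every $x>0$ we have $f(x)\le\lceil x/y\rceil f(y)\le a+sx$. Also $a+sy\le4f(y)$. The ratio $a/s$ is a power of two greater than $y/2$, so it is at least $1$. Delete duplicates, and delete any pair that is at least another pair in both entries. This does not change the minimum. When the remaining pairs are sorted by $a$, the entries $a$ strictly increase and the entries $s$ strictly decrease.
\end{proof}

In the power setting we put $g=f$. In both settings $g$ is nondecreasing and subadditive. Define the \emph{weight} of a nonnegative measure as $W(\mu)=\sum_pg(\mu(p))$. An arc $(p,q)$ of $X^*$ contributes to $\|p-q\|_1$ hyperplanes, so
\begin{equation}\label{eq:weight}
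\sum_H\sum_\pm W(\mu_H^\pm)\le4\sqrt d\,\cost(X^*).
\end{equation}

The following lemma is the core of the proof. Its bound does not grow with the number of levels.

\begin{lemma}\label{lem:summary}
Let $\tau^*$ be a level-$h$ tile, and let $\mu$ be a nonnegative integer measure of mass at most $U$ on its portals. For $\tau^*$ and each of its descendants $\tau$, one can choose a summary $S_\tau$ of mass $\mu(\tau)$ so that
\[
\sum_{\tau\text{ of level}\ \ge1}\frac{T(A_\tau,S_\tau)}{|\tau|}\le c\,W(\mu).
\]
Here $A_\tau$ is the sum of the summaries of the children of $\tau$. The constant is $c=16$ in the planar setting, and $c=\sqrt d/(1-\alpha)$ in the power setting.
\end{lemma}

We prove it in the next three subsections. Write $V_\tau=\mu(\tau)$. A level-$0$ tile has one portal, so its summary must be the restriction of $\mu$. For a tile of level at least $1$, define its \emph{saving}
\[
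\gamma_\tau=\sum_{\tau'\text{ child of }\tau}g(V_{\tau'})-g(V_\tau)\ \ge0.
\]
The savings telescope:
\begin{equation}\label{eq:telescope}
g(V_{\tau^*})+\sum_\tau\gamma_\tau=W(\mu).
\end{equation}
Tiles with $V_\tau=0$ get the zero summary and cost nothing.

\subsection{Absorbing and repacking}

This subsection and the next concern the planar setting. For an integer $V\ge1$, let $k(V)$ be the least index that attains the minimum in $g(V)$. Since the slopes decrease, $k(V)$ is nondecreasing in $V$. Write $a(V)=a_{k(V)}$ and $s(V)=s_{k(V)}$, so that $g(V)=a(V)+s(V)V$, and put $a(0)=0$. The packet size for mass $V$ is
\begin{equation}\label{eq:unit}
u(V)=\max\left(\frac{a(V)}{s(V)},\ 2^{\lceil\log(V/m)\rceil}\right).
\end{equation}
This is an integer power of two, it is nondecreasing in $V$, and $V/u(V)\le m$. The first term of \eqref{eq:unit} is the flow at which the per-unit price of the current cable catches up with its fixed price.

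\begin{claim}\label{claim:unit}
For $V\geq 1$ and $u=u(V)$,
\[
g(u)\le2a(V)+\frac{2g(V)}{m}\qquad\text{and}\qquad\frac Vu\,g(u)\le2g(V).
\]
\end{claim}
\begin{proof}
We have $g(u)\le a(V)+s(V)u$. For the first bound, use $u\le a(V)/s(V)+2V/m$ and $s(V)V\le g(V)$. For the second, $a(V)\le s(V)u$ gives $g(u)\le2s(V)u$.
\end{proof}

\textbf{Modification.} We build the summaries from the bottom up. A tile of mass $V\ge1$ will have exactly $\lfloor V/u(V)\rfloor$ packets of size $u(V)$, and a remainder of mass $V\bmod u(V)$. The remainder has a designated portal even when its mass is zero. At level $0$, everything is placed on the one portal.

Now let $\tau$ have mass $V\ge1$, and put $u=u(V)$. Let its children have masses $V_0\ge V_1$, and call them the \emph{heavy} child and the \emph{light} child. Starting from $A_\tau$, we apply one of two operations.
\begin{itemize}
\item \emph{Absorb}, if $k(V)=k(V_0)$, $u=u(V_0)$ and $V_1<u$. Move all the mass of the light child to the remainder of the heavy child. That remainder is now less than $2u$. If it is at least $u$, declare $u$ of it to be a packet.
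\item \emph{Repack}, in all other cases. Take the measure whose mass up to position $t$ is $u\lfloor A_\tau[t]/u\rfloor$. It consists of $\lfloor V/u\rfloor$ packets. Put the remaining mass on the last portal of $\tau$.
\end{itemize}
Finally, move each packet that is not on a marked portal of $\tau$ to the marked portal of its part. The result is a summary $S_\tau$ of the required form.

\textbf{Cost increase.} For measures of equal mass on $\tau$, let $D(A,B)=\int_\tau g(|A[t]-B[t]|)\,dt$. Since $g$ is nondecreasing and subadditive, $D$ obeys the triangle inequality. Also $T\le D$, because $f\le g$.

Absorbing changes the cumulative mass at any position by at most $V_1$, and repacking changes it by less than $u$. The final step moves at most $V/u$ packets, each by at most $|\tau|/m$. By Claim~\ref{claim:unit},
\begin{equation}\label{eq:step}
\frac{T(A_\tau,S_\tau)}{|\tau|}\le\frac{2g(V)}m+
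\begin{cases}g(V_1)&\text{if we absorb,}\\ g(u)&\text{if we repack.}\end{cases}
\end{equation}

\subsection{Charging}\label{sec:charge}

We keep the notation $V,V_0,V_1,u$ for the tile $\tau$. Its saving can be bounded from below in two ways.

\begin{claim}\label{claim:saving}
We have $\gamma_\tau\ge a(V_1)$. If $V_1\ge1$ and $k(V_1)<k(V_0)$, then also $\gamma_\tau\ge g(V_1)/2$.
\end{claim}
\begin{proof}
We may assume $V_1\ge1$. Using the cable of $V_0$ for the flow $V$ gives $g(V)\le g(V_0)+s(V_0)V_1$. Therefore
\[
\gamma_\tau\ge g(V_1)-s(V_0)V_1=a(V_1)+\big(s(V_1)-s(V_0)\big)V_1.
\]
We always have $s(V_0)\le s(V_1)$. If $k(V_1)<k(V_0)$, then $s(V_0)\le s(V_1)/2$.
\end{proof}

The next claim charges each transfer to three accounts: the saving, an upgrade of the cable, and an allowance for the level.

\begin{claim}\label{claim:charge}
\[
\frac{T(A_\tau,S_\tau)}{|\tau|}\le4\gamma_\tau+4\big(a(V)-a(V_0)\big)+\frac{8g(V)}m.
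\]
\end{claim}
\begin{proof}
All three terms on the right are nonnegative.

Suppose we absorb. By \eqref{eq:step}, it suffices to show $g(V_1)\le2\gamma_\tau+2g(V)/m$. This is trivial if $V_1=0$, and it follows from Claim~\ref{claim:saving} if $k(V_1)<k(V_0)$. Otherwise $k(V_1)=k(V_0)=k(V)$, so $a(V)=a(V_1)\le\gamma_\tau$. Then $V_1<u$ and Claim~\ref{claim:unit} give $g(V_1)\le g(u)\le2\gamma_\tau+2g(V)/m$.

Suppose we repack. By \eqref{eq:step} and Claim~\ref{claim:unit}, the left side is at most $2a(V)+4g(V)/m$. We bound $a(V)$ according to the reason for repacking.

\textbf{Case 1: $k(V)>k(V_0)$.} Then $a(V)\ge2a(V_0)$, so $a(V)\le2(a(V)-a(V_0))$.

\textbf{Case 2: $k(V)=k(V_0)$ and $u>u(V_0)$.} The first term of \eqref{eq:unit} is the same for $V$ and $V_0$, so $u$ equals the second term. Hence $a(V)/s(V)<u<2V/m$, and $a(V)\le2g(V)/m$.

\textbf{Case 3: $k(V)=k(V_0)$ and $V_1\ge u$.} If $k(V_1)=k(V)$, then $a(V)=a(V_1)\le\gamma_\tau$. Otherwise Claim~\ref{claim:saving} gives
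\[
2\gamma_\tau\ge g(V_1)\ge s(V)V_1\ge s(V)u\ge a(V).
\]
The claimed bound follows in each case.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:summary} in the planar setting]
Sum Claim~\ref{claim:charge} over all tiles of level at least $1$. We show that each of the three accounts totals at most $W(\mu)$.

For the savings, this is \eqref{eq:telescope}.

For the upgrades, write $V_{\tau,0}$ and $V_{\tau,1}$ for the masses of the heavy and light child of $\tau$. Every tile other than $\tau^*$ is the heavy or the light child of exactly one tile. Hence
\[
\sum_\tau\big(a(V_\tau)-a(V_{\tau,0})\big)\le a(V_{\tau^*})+\sum_\tau a(V_{\tau,1})\le g(V_{\tau^*})+\sum_\tau\gamma_\tau=W(\mu),
\]
where the second inequality uses Claim~\ref{claim:saving}.

For the allowances, subadditivity gives $\sum g(V_\tau)\le W(\mu)$ over the tiles of any one level. There are $h\le m$ levels, so $\sum_\tau g(V_\tau)/m\le W(\mu)$.

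The total is at most $(4+4+8)W(\mu)$.
\end{proof}

\subsection{Power costs}

When $f(x)=x^\alpha$, absorbing always saves a fixed fraction of the weight that is moved. This is why no packets are needed, and why the dimension does not matter.

\begin{proof}[Proof of Lemma~\ref{lem:summary} in the power setting]
We may take $f(x)=x^\alpha$. Let the children of $\tau$ have masses $V_0,V_1,\dots$, where $V_0\geq 1$ is the largest. Put all the mass of $\tau$ at the remainder of that child. Then $T(A_\tau,S_\tau)\le\sqrt d\,|\tau|\sum_{i\ge1}V_i^\alpha$. By concavity,
\[
V_\tau^\alpha\le V_0^\alpha+\alpha V_0^{\alpha-1}\sum_{i\ge1}V_i\le V_0^\alpha+\alpha\sum_{i\ge1}V_i^\alpha.
\]
So $\gamma_\tau\ge(1-\alpha)\sum_{i\ge1}V_i^\alpha$, and the lemma follows from \eqref{eq:telescope}.
\end{proof}

\subsection{Concluding the analysis}

\begin{proposition}\label{prop:bounded}
In both settings, the algorithm with a suitable $r=\Theta(1/\eps)$ outputs a feasible network of cost at most $(1+\eps)\opt$, in time $(M/\eps)^{O(1/\eps^{d-1})}$. The hidden constants depend only on $d$ and $\alpha$.
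\end{proposition}
\begin{proof}
Fix a group, and choose the shift $v$ uniformly at random. For each integer hyperplane $H$ and each sign, apply Lemma~\ref{lem:summary} to $\mu_H^\pm$ on every level-$h$ tile of $H$. This defines summaries $S_\tau^\pm$ on all tiles, and hence an interface for every cube. These interfaces are compatible at every transition. No flow of $X^\circ$ crosses the boundary of the root, so the root has the all-zero interface. In each unit cube, the arcs of $X^\circ$ form a network that the base case may use. Thus the value returned is at most $\cost(X^\circ)$ plus the cost of the transfers.

A level-$j$ tile on $H$ is used in a transfer only if $H$ contains facets of level-$j$ cubes, and then it is used at most twice for each sign. For $j<h$, this event has probability $2^{-j}$, and it depends only on the coordinate of $v$ normal to $H$. The tiles and summaries on $H$ depend only on the other coordinates of $v$, so they are independent of the event. The transfers at level $h$ cost nothing. Since $2^{-j}=1/(r|\tau|)$ for a level-$j$ tile, the expected cost of all transfers is at most
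\[
\frac2r\sum_H\sum_\pm\mathbb{E}\sum_{\tau\subset H}\frac{T(A_\tau^\pm,S_\tau^\pm)}{|\tau|}
\le\frac{2c}r\sum_H\sum_\pm W(\mu_H^\pm)\le\frac{8c\sqrt d}r\cost(X^*),
\]
by Lemma~\ref{lem:summary} and \eqref{eq:weight}. The best shift does at least as well as the expectation.

Now use \eqref{eq:portal}, sum over the groups, and apply Lemma~\ref{lem:pre}. The output costs at most
\[
\left(1+\frac{2d+8c\sqrt d}r\right)\left(1+\frac{2\sqrt d}r\right)\opt+\frac{\sqrt d}r\opt=\big(1+O(1/r)\big)\opt.
\]
Take $r$ to be a large enough power of two with $r=O(1/\eps)$. The running time was bounded in Section~\ref{sec:algo}.
\end{proof}

Theorem~\ref{thm:plane} is the planar case of Proposition~\ref{prop:bounded}.

\section{Large supplies}\label{sec:large}

We now assume prescribed integer supplies written in binary, and $f(2^\kappa x)\ge2f(x)$ for $x\ge1$. We again work with a window of magnitudes, this time on the binary digits of the flows in a known solution. Each window gives an instance with small supplies. The position of the windows is chosen by the shifting technique \cite{hm,baker}. The error will be proportional to the cost of the known solution, so we repeat the procedure, starting from the following one.

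\begin{claim}\label{claim:mst}
Routing the supplies along a Euclidean minimum spanning tree of the terminals costs at most $n\opt$.
\end{claim}
\begin{proof}
Consider a tree edge of length $\ell$. Let $Z$ be the set of terminals on one side of it, and let $B$ be their total supply. The edge costs $\ell f(|B|)$, and every terminal outside $Z$ is at distance at least $\ell$ from $Z$. Let $\varphi$ be the distance to $Z$. For $0<t<\ell$, the arcs of an optimal network with exactly one endpoint in $\{\varphi\le t\}$ carry total flow at least $|B|$. So their values $f(x_e)$ sum to at least $f(|B|)$. Integrate over $t$. Since $\varphi$ is $1$-Lipschitz, this gives $\opt\ge\ell f(|B|)$.
\end{proof}

\textbf{The windows.} Let $\eta=\eps/8$, $\Gamma=\log(4n)+1+2\kappa$, and $K=\lceil2\Gamma/\eta\rceil$. Let $Y$ be a feasible forest with at most $2n$ arcs and integer flows. Write $\lfloor Y\rfloor_j$ for $Y$ with every flow rounded down to a multiple of $2^j$.

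For an offset $o\in\{1,\dots,K\}$, put $j_0=0$ and $j_w=o+(w-1)K$ for $w\ge1$. \emph{Window $w$} is the instance whose supplies are
\[
\beta_w=\partial\big(\lfloor Y\rfloor_{j_w}-\lfloor Y\rfloor_{j_{w+1}}\big).
\]
Let $\opt_w$ be its optimal cost. The $\beta_w$ sum to $\partial Y$, so solutions of all the windows together form a feasible network. Only polynomially many windows are nonzero.

The supplies of window $w$ are multiples of $2^{j_w}$. Divide them by $2^{j_w}$, and replace $f(x)$ by $f(2^{j_w}x)$. This gives an equivalent instance with $M\le4n2^K$, which belongs to the same setting as the original one.

\begin{lemma}\label{lem:windows}
For some offset, $\sum_w\opt_w\le(1+\eta)\opt+\eta\cost(Y)$.
\end{lemma}
\begin{proof}
Let $X$ be an optimal forest with at most $2n$ arcs and integer flows. The arcs of $X$, together with the reversed arcs of $Y$, form a circulation on at most $4n$ arcs. Decompose it into at most $4n$ simple directed cycles with positive integer weights. Keep only the cycles of weight at least $2^j$, and let $X^j$ and $Y^j$ be the resulting flows on the arcs of $X$ and of $Y$. Then $\partial X^j=\partial Y^j$, $X^0=X$ and $Y^0=Y$.

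Consider an arc of $X$ or $Y$ with original flow $x$. If $2^j>x$, its flow at stage $j$ is zero. Otherwise it has lost at most $\min(x,4n2^j)$. Define errors on the arcs of $X$ and of $Y$, respectively, by
\[
E_e^j=X_e^j-x_e\mathbf{1}[2^j\le x_e],\qquad R^j=Y^j-\lfloor Y\rfloor_j.
\]
Both vanish for $j=0$. On an arc with original flow $x$, the error is zero when $2^j>x$. Otherwise its absolute value is at most $\min(x,4n2^j)$.

At most $\log(4n)+1$ indices $j$ satisfy $2^j\le x<4n2^j$. For the indices with $4n2^j\le x$, the growth condition gives $\sum_jf(4n2^j)\le2\kappa f(x)$. Therefore
\begin{equation}\label{eq:errors}
\sum_{j\ge1}\cost(E^j)\le\Gamma\cost(X),\qquad\sum_{j\ge1}\cost(R^j)\le\Gamma\cost(Y).
\end{equation}

Since $\partial\lfloor Y\rfloor_j=\partial(X^j-R^j)$, window $w$ is served by the network
\[
\big(X^{j_w}-X^{j_{w+1}}\big)-R^{j_w}+R^{j_{w+1}}.
\]
On an arc $e$ of $X$, the sequence $x_e\mathbf{1}[2^{j_w}\le x_e]$ drops from $x_e$ to $0$ exactly once as $w$ grows. By subadditivity,
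\[
\sum_w\opt_w\le\cost(X)+2\sum_{w\ge1}\big(\cost(E^{j_w})+\cost(R^{j_w})\big).
\]
Each $j\ge1$ occurs as some $j_w$ for exactly one of the $K$ offsets. By \eqref{eq:errors}, the right side is on average at most $\opt+(2\Gamma/K)(\opt+\cost(Y))$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:branched} and~\ref{thm:growth}]
For Theorem~\ref{thm:branched}, first multiply the supplies by a common denominator. This multiplies all costs by the same factor. The growth condition holds with $\kappa=\lceil1/\alpha\rceil$.

Start with the network $Y$ of Claim~\ref{claim:mst}. In one \emph{round}, we try every offset and solve each nonzero window within a factor $1+\eta$ by Proposition~\ref{prop:bounded}. We keep the cheapest union, and use Claim~\ref{claim:forest} to turn it into the next forest $Y'$. By Lemma~\ref{lem:windows},
\[
\cost(Y')\le(1+\eta)\big((1+\eta)\opt+\eta\cost(Y)\big)\le(1+3\eta)\opt+2\eta\cost(Y).
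\]
Since $\eta\le1/8$, we have $(1+3\eta)/(1-2\eta)\le1+7\eta$. After $t=\lceil\log(n/\eta)\rceil$ rounds, the cost is therefore at most
\[
(1+7\eta)\opt+(2\eta)^tn\opt\le(1+\eps)\opt.
\]

Every window has $M=(n2^\kappa)^{O(1/\eps)}$. By Proposition~\ref{prop:bounded}, the total time is $(n2^\kappa)^{O(1/\eps^2)}$ in the planar setting, and $n^{O(1/\eps^d)}$ in the power setting.
\end{proof}

\section{Discussion}\label{sec:discuss}

We have given a PTAS for branched transport in every fixed dimension, and for every concave cost in the plane when the total supply is polynomial. Three cases are not covered.

The first is a general concave cost in dimension $d\ge3$. Locating packets to within a $1/h$ fraction of a tile then takes about $h^{d-1}$ bits, so our summaries are no longer polynomial in number.

The second is exponentially large supplies together with a cost that is almost constant over an exponentially long range. Exact cancellations between supplies can matter there, and the errors in \eqref{eq:errors} need not decay.

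The third is cables with hard capacities, whose cost is subadditive but need not be concave. For these we do not improve on the quasi-polynomial bound of \cite{czumaj}. The planar case of Lemma~\ref{lem:summary} uses only monotonicity and subadditivity of $f$. What we lack is a substitute for Claim~\ref{claim:forest} that bounds the number of junctions.

Finally, the exponents in our running times grow with $1/\eps$ and their constants are large. It would be interesting to find a scheme whose exponent does not depend on $\eps$.

\appendices
\section{Finite precision}\label{app:precision}

Lengths and values of $f$ may be irrational. The preprocessing and the minimum spanning tree only compare distances, which can be done exactly on their squares. Every value in the dynamic program is a sum of nonnegative terms $\ell f(x)$. If each term is computed within a factor $1+\xi$, the network found is within a factor $(1+\xi)^2$ of the best one available to the dynamic program. The same loss occurs when we choose between shifts or offsets, and in each cycle cancellation of Claim~\ref{claim:forest}. The number of such steps is bounded by the running time. So taking $\xi$ to be $\eps$ divided by a polynomial in that bound, and running the algorithm with $\eps/2$, preserves all our guarantees.

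In Section~\ref{sec:large}, junctions from one round become terminals in the next, so we also check the size of their coordinates. Scale the input coordinates to integers. If the terminals of a window lie in $2^{-t}\mathbb{Z}^d$ and $\Delta>0$, then $\Delta\ge2^{-t}$, and so $\lambda\ge2^{-t}/(2rM^2)$. Every new vertex lies in $(\lambda/2r)\mathbb{Z}^d$, within distance $O(M^3\Delta)$ of a terminal. Each round therefore adds only $O(\log(rM))$ bits to the coordinates.

\begin{thebibliography}{99}

\bibitem{mergeable} P. K. Agarwal, G. Cormode, Z. Huang, J. M. Phillips, Z. Wei, and K. Yi, ``Mergeable summaries,'' \emph{ACM Transactions on Database Systems}, vol.~38, 2013.

\bibitem{arora} S. Arora, ``Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems,'' \emph{Journal of the ACM}, vol.~45, 1998.

\bibitem{arr} S. Arora, P. Raghavan, and S. Rao, ``Approximation schemes for Euclidean $k$-medians and related problems,'' in \emph{STOC}, 1998.

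\bibitem{aa} B. Awerbuch and Y. Azar, ``Buy-at-bulk network design,'' in \emph{FOCS}, 1997.

\bibitem{baker} B. S. Baker, ``Approximation algorithms for NP-complete problems on planar graphs,'' \emph{Journal of the ACM}, vol.~41, 1994.

\bibitem{bcm} M. Bernot, V. Caselles, and J.-M. Morel, \emph{Optimal Transportation Networks: Models and Theory}, Lecture Notes in Mathematics 1955. Springer, 2009.

\bibitem{pipeline} S. Bhaskaran and F. J. M. Salzborn, ``Optimal design of gas pipeline networks,'' \emph{Journal of the Operational Research Society}, vol.~30, 1979.

\bibitem{ca} V. Cohen-Addad, ``Approximation schemes for capacitated clustering in doubling metrics,'' in \emph{SODA}, 2020.

\bibitem{compton} S. Compton, ``Efficient $\eps$-approximate minimum-entropy couplings,'' arXiv:2509.19598, 2025.

\bibitem{czumaj} A. Czumaj, J. Czyzowicz, L. G\k{a}sieniec, J. Jansson, A. Lingas, and P. Zylinski, ``Approximation algorithms for buy-at-bulk geometric network design,'' \emph{International Journal of Foundations of Computer Science}, vol.~22, 2011.

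\bibitem{frt} J. Fakcharoenphol, S. Rao, and K. Talwar, ``A tight bound on approximating arbitrary metrics by tree metrics,'' \emph{Journal of Computer and System Sciences}, vol.~69, 2004.

\bibitem{ggj} M. R. Garey, R. L. Graham, and D. S. Johnson, ``The complexity of computing Steiner minimal trees,'' \emph{SIAM Journal on Applied Mathematics}, vol.~32, 1977.

\bibitem{gilbert} E. N. Gilbert, ``Minimum cost communication networks,'' \emph{Bell System Technical Journal}, vol.~46, 1967.

\bibitem{gr} F. Grandoni and T. Rothvo{\ss}, ``Network design via core detouring for problems without a core,'' in \emph{ICALP}, 2010.

\bibitem{gmm} S. Guha, A. Meyerson, and K. Munagala, ``A constant factor approximation for the single sink edge installation problem,'' \emph{SIAM Journal on Computing}, vol.~38, 2009.

\bibitem{hm} D. S. Hochbaum and W. Maass, ``Approximation schemes for covering and packing problems in image processing and VLSI,'' \emph{Journal of the ACM}, vol.~32, 1985.

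\bibitem{lippmann} P. Lippmann, E. Fita Sanmart\'in, and F. A. Hamprecht, ``Theory and approximate solvers for branched optimal transport with multiple sources,'' in \emph{NeurIPS}, 2022.

\bibitem{msm} F. Maddalena, S. Solimini, and J.-M. Morel, ``A variational model of irrigation patterns,'' \emph{Interfaces and Free Boundaries}, vol.~5, 2003.

\bibitem{mitchell} J. S. B. Mitchell, ``Guillotine subdivisions approximate polygonal subdivisions: A simple polynomial-time approximation scheme for geometric TSP, $k$-MST, and related problems,'' \emph{SIAM Journal on Computing}, vol.~28, 1999.

\bibitem{os} E. Oudet and F. Santambrogio, ``A Modica--Mortola approximation for branched transport and applications,'' \emph{Archive for Rational Mechanics and Analysis}, vol.~201, 2011.

\bibitem{salman} F. S. Salman, J. Cheriyan, R. Ravi, and S. Subramanian, ``Approximating the single-sink link-installation problem in network design,'' \emph{SIAM Journal on Optimization}, vol.~11, 2001.

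\bibitem{xia} Q. Xia, ``Optimal paths related to transport problems,'' \emph{Communications in Contemporary Mathematics}, vol.~5, 2003.

\end{thebibliography}

\end{document}
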